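\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\Dprod}{\mathbb{D}_{\mathrm{prod}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
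\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\Accept}{\mathsf{Accept}}
\newcommand{\Reject}{\mathsf{Reject}}
\newcommand{\Abstain}{\mathsf{Abstain}}

\title{Distribution-Robust Monotonicity Testing Costs $2^{\Theta(\sqrt n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A distribution-robust tester may abstain when its input distribution violates its assumptions, but it may not answer wrongly. For monotonicity on $\zo^n$, Chen, Ferreira Pinto Jr., Harms and Servedio proved an upper bound of $n^{O(\sqrt n/\eps)}$ and a non-adaptive lower bound of $2^{\Omega(n^{1/4})}$. They asked whether adaptive testers can have polynomial cost.

We show that for every fixed $\eps\in(0,1/2)$ the cost is $2^{\Theta(\sqrt n)}$, with or without adaptivity, both for the uniform distribution and for product distributions over $\R^n$. For the uniform distribution and all $\eps\ge 2^{-n}$, the exponent is $\sqrt{n\log(1/\eps)}$ up to a factor $O(\log n)$.

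The upper bound for fixed $\eps$ comes from a general theorem: Boolean functions of total influence at most $K$ have metric entropy $2^{O(K/\eps)}\log n$ at scale $\eps$. In particular, monotone functions can be learned from $2^{O(\sqrt n/\eps)}$ samples. This removes the logarithm from the exponent of Bshouty and Tamon's sample bound, and is optimal.
\end{abstract}

\section{Introduction}

A monotonicity tester built for the uniform distribution needs only $\widetilde O(\sqrt n)$ queries \cite{KMS18}, but its answer is of no use to someone whose inputs come from a different distribution. A tester that works under every distribution needs $2^{\Omega(n)}$ queries \cite{HK07}. Chen, Ferreira Pinto Jr., Harms and Servedio \cite{CFHS26} proposed a compromise: the tester may decline to answer under an unexpected distribution, provided that it does not mislead. This paper determines the price of that guarantee for monotonicity. The following example shows where the difficulty lies.

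\begin{example}
Let $\cD$ be supported on exponentially many random pairs $x\prec y$ at distance about $\sqrt n$, and let $f(x)=1$ and $f(y)=0$ on each pair. Then $f$ is far from monotone under $\cD$. Yet the samples can look uniform, and $f$ can be extremely close to monotone under the uniform distribution. A tester that samples $x$ is unlikely to sample $y$ as well, so it must find some other evidence. Searching for $y$ exhaustively costs $n^{\Theta(\sqrt n)}$ queries. We will see that the logarithm in this exponent can be saved, and that nothing more can.
\end{example}

\subsection{Distribution-Robust Testing}

Write $\dist_\cD(f,g)=\Pr_{x\sim\cD}[f(x)\ne g(x)]$. Call $f$ \emph{$\eps$-far} under $\cD$ if $\dist_\cD(f,g)>\eps$ for all monotone $g$.

\begin{definition}[\cite{CFHS26}]
Let $\bbD$ be a class of distributions. A \emph{$\bbD$-robust} monotonicity tester can query a Boolean function $f$ and draw labeled samples from an arbitrary distribution $\cD$. It returns $\Accept$, $\Reject$ or $\Abstain$, and with probability at least $3/4$ all of the following hold.
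\begin{enumerate}
\item \textbf{Completeness.} It does not reject if $f$ is monotone.
\item \textbf{Soundness.} It does not accept if $f$ is $\eps$-far under $\cD$.
\item \textbf{Assertiveness.} It does not abstain if $\cD\in\bbD$.
\end{enumerate}
A \emph{$\bbD$-picky} tester only has to accept with probability at least $3/4$ when $f$ is monotone and $\cD\in\bbD$, and with probability at most $1/4$ when $f$ is $\eps$-far under $\cD$.
\end{definition}

Every robust tester is picky. The \emph{cost} of a tester is its number of samples plus its number of queries. A tester is \emph{non-adaptive} if it chooses all its queries after seeing the samples and before seeing any answer. We write $\cU$ for the uniform distribution on $\zo^n$, and $\Dprod$ for the class of product distributions on $\R^n$.

\subsection{Results}

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1/2)$. The optimal cost of $\{\cU\}$-robust monotonicity testing over $\zo^n$ is $2^{\Theta(\sqrt n)}$, and so is the optimal cost of $\Dprod$-robust monotonicity testing over $\R^n$. The upper bounds are non-adaptive, and the lower bounds hold for adaptive testers.
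\end{theorem}

This improves both sides of the bounds in \cite[Theorems 1.5, 1.7 and 1.12]{CFHS26}; see Table~\ref{tab}. It also settles two problems from that paper. There is no adaptive robust tester of polynomial cost (Problem 1.15). Together with \cite{KMS18}, this separates adaptive distribution-specific testing from adaptive robust testing (Problem 1.14).

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l|l}
 & Previous lower bound & Previous upper bound & This paper\\ \hline
$\{\cU\}$-robust, non-adaptive & $2^{\Omega(n^{1/4})}$ \cite{CFHS26} & $n^{O(\sqrt n)}$ \cite{CFHS26} & $2^{\Theta(\sqrt n)}$\\
$\{\cU\}$-robust, adaptive & polynomial & $n^{O(\sqrt n)}$ \cite{CFHS26} & $2^{\Theta(\sqrt n)}$\\
$\Dprod$-robust, adaptive & polynomial & $2^{\widetilde O(\sqrt n)}$ \cite{CFHS26} & $2^{\Theta(\sqrt n)}$\\
Learning under $\cU$ & $2^{\Omega(\sqrt n)}$ \cite{BCOST15} & $n^{O(\sqrt n)}$ \cite{BT96} & $2^{\Theta(\sqrt n)}$
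\end{tabular}
\caption{Sample and query costs for monotone functions, for a small constant $\eps$.}
\label{tab}
\end{table}

\subsection{Techniques and Theorem Statements}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:upper} and~\ref{thm:lower} below.

\subsubsection{Algorithmic Technique I: Small Covers}

Proper learners give robust testers \cite{CFHS26}, and a class with a small cover can be learned from few samples. Our main technical result bounds the covers of all functions of small influence.

\begin{theorem}\label{thm:entropy}
Let $K\ge1$ and $0<\eps<1$. Let $\mathcal F$ be a family of Boolean functions on $\zo^n$, each of total influence at most $K$, with $\dist_\cU(f,g)>\eps$ for all distinct $f,g\in\mathcal F$. Then
\[ \log|\mathcal F|\le 2^{O(K/\eps)}\log 2n .\]
\end{theorem}

For constant $\eps$, the best earlier bound we know is $2^{O(K\log K)}\log 2n$. It follows from the Fourier concentration theorem of Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS20}. The bound in Theorem~\ref{thm:entropy} would follow from the Fourier entropy-influence conjecture \cite{FK96}, which is open (see \cite{PS26}). We do not prove that conjecture: our covers need not consist of sparse polynomials.

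The proof measures the complexity of a random function by adding up, over all $a$, the error of its best description with about $2^a$ bits. The key step, Lemma~\ref{lem:sub}, shows that this quantity is nearly subadditive: the complexity of a matrix is at most that of a random row plus that of a random column. It is a nonlinear analogue of the subadditivity of von Neumann entropy. We apply it recursively, splitting the variables at random to halve the degree, as in \cite{BK97,KKLMS20}. Friedgut's junta argument \cite{Fri98} keeps the number of variables under control.

\begin{theorem}\label{thm:upper}
Let $\bbD$ be $\{\cU\}$ or $\Dprod$, and let $0<\eps<1$. Monotone functions can be properly learned to error $\eps$ under $\bbD$ from $2^{O(\sqrt n/\eps)}$ samples. They have a non-adaptive $\bbD$-robust tester of cost $2^{O(\sqrt n/\eps)}$.
\end{theorem}

For $\eps$ below an absolute constant, learning monotone functions under $\cU$ needs $2^{\Omega(\min\{\sqrt n/\eps,n\})}$ samples \cite{BCOST15}, and so does sample-based testing \cite{Bla24}. The known upper bounds had an extra factor $\log n$ in the exponent \cite{BT96,Bla24}. A learner gives a sample-based tester, and $2^{O(n)}$ samples reveal the whole function, so Theorem~\ref{thm:upper} closes both gaps.

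\begin{corollary}
For $\eps$ below an absolute constant, learning and sample-based testing of monotone functions under $\cU$ both have sample complexity $2^{\Theta(\min\{\sqrt n/\eps,\,n\})}$.
\end{corollary}

\subsubsection{Algorithmic Technique II: Local Search}

For small $\eps$, robust testing is much cheaper than learning. Throughout the paper, put
\[ \tau=\sqrt{n\log(1/\eps)} .\]
The next result is elementary. It uses the familiar restriction to the middle layers (see, for instance, \cite{LRV22}).

\begin{theorem}\label{thm:local}
For $2^{-n}\le\eps\le1/2$, there is a non-adaptive monotonicity tester over $\zo^n$ that is robust with respect to all product distributions on $\zo^n$ and uses $O(1/\eps)$ samples and $(2n/\tau)^{O(\tau)}$ queries.
\end{theorem}

\subsubsection{Lower Bound for Testing Monotonicity}

\begin{theorem}\label{thm:lower}
For every $\gamma>0$ there is $c>0$ such that, for all large $n$ and $2^{-n}\le\eps\le1/2-\gamma$, every adaptive $\{\cU\}$-picky or $\Dprod$-picky monotonicity tester has cost at least $2^{c\tau}$.
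\end{theorem}

As in \cite{HK07,CFHS26}, the hard distribution is supported on comparable pairs. As in \cite{CDLNS24,CFHS26}, the function is built from Talagrand's random DNFs \cite{Tal96}. The new idea is to give the two ends of a pair different DNFs. Each DNF is used at the nearby points that are closer to its own end, and both are used far away. A tester may learn every term at its own end, but this tells it nothing about where the other end is. Changing a function on large balls around the support is an idea from the junta lower bound of \cite{LCSSX18}.

\subsection{Discussion and Open Problems}

Our bounds have exponents of the same order when $\eps$ is constant and when $\eps=2^{-\Theta(n)}$. In between they fall short of this, by a factor $O(\min\{1/\eps,\log(2n/\tau)\})$ in the exponent.

\begin{problem}
Is there a $\{\cU\}$-robust monotonicity tester of cost $2^{O(\tau)}$ for every $\eps$?
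\end{problem}

Theorem~\ref{thm:upper} bounds samples and queries only. Its learner searches a very large cover, whereas the $n^{O(\sqrt n/\eps)}$ bound of \cite{CFHS26} also applies to running time.

\begin{problem}
For constant $\eps$, can monotone functions be learned, or robustly tested, in time $2^{O(\sqrt n)}$?
\end{problem}

\subsection{Notation and Conventions}

Logarithms written $\log$ are in base $2$. We write $|x|$ for Hamming weight and $d(x,y)$ for Hamming distance. Norms and inner products on a finite set use the uniform probability measure. Functions on $\R^n$ are assumed measurable. See \cite{OD14} for standard Fourier analysis.

\section{Algorithmic Technique I: Small Covers}\label{sec:entropy}

In this section Boolean functions take values $\pm1$, and \emph{bounded} means taking values in $[-1,1]$. For $f\colon\zo^n\to\R$ let $\partial_if(x)=(f(x^{i\to1})-f(x^{i\to0}))/2$, and put
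\[ I(f)=\sum_i\|\partial_if\|_1,\qquad \|f\|_{\le d}^2=\sum_{|S|\le d}\widehat f(S)^2 .\]
For Boolean $f$, the quantity $I(f)$ is the usual total influence $\sum_S|S|\widehat f(S)^2$.

All random functions in this section have finitely many possible outcomes. A \emph{$q$-bit code} for a random function $f$ is a function $M$ of $f$ that takes at most $2^q$ values. Define
\[ e_d(f,q)=\min_{q\text{-bit codes }M}\ \E\,\big\|f-\E[f\mid M]\big\|_{\le d}^2 .\]
This is nonincreasing in $q$. If $f$ is bounded then so is $\E[f\mid M]$. Among all functions determined by $M$, the conditional expectation minimizes the mean squared error in each Fourier coefficient separately. So any way of decoding $M$ gives an upper bound on $e_d$. Also, the mean squared error of $\E[f\mid M]$ at $S$ is at most $\E\,\widehat f(S)^2$.

We will deduce Theorem~\ref{thm:entropy} from the following statement.

\begin{proposition}\label{prop:main}
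There is an absolute constant $P$ such that, for all integers $n,d\ge1$ and every bounded random function $f$ on $\zo^n$,
\begin{equation}\label{eq:adm}
\sum_{a=0}^\infty e_d\big(f,\,2^{Pd+a}\log 2n\big)\le P\,\big(\E I(f)+d\big).
\end{equation}
\end{proposition}

\subsection{General Method: Rows and Columns}

It is essential that the two sums on the right of \eqref{eq:sub} have coefficient $1$, since the lemma will be applied at about $\log d$ levels of a recursion.

\begin{lemma}[Subadditivity]\label{lem:sub}
Let $X,Y$ be finite sets, let $W\ge1$ be an integer, and let $B,Q\ge1$. Let $\Theta_X,\Theta_Y$ be positive semidefinite operators on $L^2(X),L^2(Y)$ whose $L^\infty\to L^\infty$ norms are at most $B$. For random functions on $X\times Y$, write
\[ \langle U,V\rangle_\Theta=\E\langle U,(\Theta_X\otimes\Theta_Y)V\rangle,\qquad \|U\|_\Theta^2=\langle U,U\rangle_\Theta .\]
Let $F$ be a random function on $X\times Y$, and let $R_a,C_a$ $(0\le a<W)$ be determined by $F$. Suppose every row $R_a(x,\cdot)$ lies in a fixed set $\mathcal R_a$ and every column $C_a(\cdot,y)$ lies in a fixed set $\mathcal C_a$, where each of these sets consists of at most $2^{2^aQ}$ bounded functions.

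Then there are codes $M_0,\dots,M_{W-1}$ for $F$, where $M_k$ has $2^k\cdot300W^5B^4Q^2$ bits, such that
\begin{equation}\label{eq:sub}
\sum_{k<W}\big\|F-\E[F\mid M_k]\big\|_\Theta^2\le\sum_{a<W}\|F-R_a\|_\Theta^2+\sum_{b<W}\|F-C_b\|_\Theta^2+1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $N=\lceil256W^4B^4Q\rceil$. Draw $y_1,\dots,y_{2^WN}$ uniformly from $Y$, independently of each other and of $F$. The code $M_k$ lists the columns $C_b(\cdot,y_i)$ for all $b\le k$ and $i\le2^{k-b}N$. This takes at most $W2^kNQ$ bits, as required.

Let $E_k$ be conditional expectation given $M_k$ and all the $y_i$, and let $E_W$ be the identity. Since $M_{k+1}$ determines $M_k$, these are nested orthogonal projections for $\langle\cdot,\cdot\rangle_\Theta$. We prove \eqref{eq:sub} with $E_kF$ in place of $\E[F\mid M_k]$. Fixing the best outcome of the $y_i$ then gives the lemma.

\medskip\noindent\textbf{Step 1: rows and columns become uncorrelated.} We claim that
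\begin{equation}\label{eq:cov}
\big|\langle R_a,\,C_b-E_kC_b\rangle_\Theta\big|\le4B^2\sqrt{Q/N}\qquad\text{whenever }a+b\le k\le W .
\end{equation}
This is trivial for $k=W$, so let $k<W$. Let $\widetilde C$ be obtained by applying $\Theta_X$ to each column of $C_b$. For fixed $x\in X$ and $\rho\in\Theta_Y\mathcal R_a$, put
\[ \ell_x(\rho)=\frac1{|Y|}\sum_{y\in Y}\rho(y)\widetilde C(x,y),\qquad
\ell'_x(\rho)=\frac1{2^aN}\sum_{i\le2^aN}\rho(y_i)\widetilde C(x,y_i),\]
and let $Z_x=\max_\rho|\ell_x(\rho)-\ell'_x(\rho)|$. Given $F$, each $\ell'_x(\rho)$ is an average of independent variables in $[-B^2,B^2]$ with mean $\ell_x(\rho)$. Hoeffding's lemma and the sub-Gaussian maximal inequality give
\[ \E Z_x\le B^2\sqrt{\frac{2\ln(2|\mathcal R_a|)}{2^aN}}\le2B^2\sqrt{Q/N}. \]
Since $a\le k-b$, the code $M_k$ contains the columns used in $\ell'_x(\rho)$. Hence $E_k\ell'_x(\rho)=\ell'_x(\rho)$, and so
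\[ \max_\rho|\ell_x(\rho)-E_k\ell_x(\rho)|\le Z_x+E_kZ_x .\]
The inner product in \eqref{eq:cov} is the expectation, over $F$, the $y_i$ and a uniform $x$, of the function $\rho\mapsto\ell_x(\rho)-E_k\ell_x(\rho)$ evaluated at $\rho=\Theta_YR_a(x,\cdot)$. This proves \eqref{eq:cov}.

\medskip\noindent\textbf{Step 2: summing over scales.} The operators $\Delta_k=E_{k+1}-E_k$, for $0\le k<W$, are mutually orthogonal projections. Therefore
\begin{equation}\label{eq:layers}
\sum_{k<W}\|F-E_kF\|_\Theta^2=\sum_{k<W}(k+1)\|\Delta_kF\|_\Theta^2=\sum_{k<W}\ \sum_{a+b=k}\|\Delta_kF\|_\Theta^2 .
\end{equation}
Expanding the inequality $\|\Delta_k(F-R_a-C_b)\|_\Theta^2\ge0$ gives
\[ \|\Delta_kF\|_\Theta^2\le\|\Delta_k(F-R_a)\|_\Theta^2+\|\Delta_k(F-C_b)\|_\Theta^2+2\langle R_a,\Delta_kC_b\rangle_\Theta .\]
Substitute this into \eqref{eq:layers}. For fixed $a$, each $k$ occurs at most once, so the first terms sum to at most $\|F-R_a\|_\Theta^2$. Likewise, for fixed $b$ the second terms sum to at most $\|F-C_b\|_\Theta^2$. By \eqref{eq:cov} at $k$ and $k+1$, each of the at most $W^2$ last terms is at most $16B^2\sqrt{Q/N}\le W^{-2}$.
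\end{proof}

\subsection{Approximation by Juntas}

Write $f_J$ for the average of $f$ over the coordinates outside $J$. If $f$ is bounded then so is $f_J$, and $I(f_J)\le I(f)$. Part (a) below is Friedgut's argument \cite{Fri98}.

\begin{lemma}\label{lem:junta}
Let $d,\ell\ge1$ be integers.
\begin{enumerate}
\item[(a)] For every bounded $f$ there is a set $J$ with $|J|\le d8^\ell$ and $\|f-f_J\|_{\le d}^2\le3^d2^{-\ell}I(f)$.
\item[(b)] For every bounded random $f$ on $\zo^n$,
\[ \sum_{a\ge33d^2}e_d(f,2^a\log2n)\le22d\,(3/8)^d\,(\E I(f)+1). \]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w_i=\sum_{S\ni i,\,|S|\le d}\widehat f(S)^2$ and $J=\{i:w_i\ge8^{-\ell}\}$. Since $\sum_iw_i\le d$, we have $|J|\le d8^\ell$. Hypercontractivity and $|\partial_if|\le1$ give
\[ w_i\le3^d\|\partial_if\|_{4/3}^2\le3^d\|\partial_if\|_1^{3/2}. \]
For $i\notin J$ it follows that $w_i=w_i^{1/3}w_i^{2/3}\le2^{-\ell}3^d\|\partial_if\|_1$. Now use $\|f-f_J\|_{\le d}^2\le\sum_{i\notin J}w_i$.

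(b) Let $\ell\ge3d$ and take $J$ from (a). Then $|J|+1\le2^{4\ell}$, so $J$ has at most $N=2^{4d\ell}$ subsets of size at most $d$. Encode $J$ with $2^{4\ell}\log2n$ bits. Encode the Fourier coefficients of those subsets, rounded to multiples of $2^{-\ell}/N$, with $2^{\ell+1}N^2$ bits. Rounding adds at most $2^{-\ell}$ to the squared error, so
\[ e_d(f,2^{11d\ell}\log2n)\le3^d2^{-\ell}(\E I(f)+1). \]
Use this for the $11d$ integers $a\in[11d\ell,11d(\ell+1))$, and sum over $\ell\ge3d$.
\end{proof}

\subsection{Halving the Degree}

Projection onto low degrees has a large $L^\infty$ norm, so we use a smoothed version in Lemma~\ref{lem:sub}. Put
\[ d'=\lceil d/2+3d^{0.9}\rceil,\qquad \delta=d^{-10},\qquad B=3^{\lceil\sqrt d\rceil}. \]

\begin{lemma}\label{lem:filter}
For all large $d$ there is $\theta\colon\mathbb Z_{\ge0}\to[0,1]$ with $\theta(k)\ge1-\delta$ for $k\le d/2+d^{0.9}$ and $\theta(k)\le\delta$ for $k\ge d'$, such that on every cube the operator $\chi_S\mapsto\theta(|S|)\chi_S$ has $L^\infty\to L^\infty$ norm at most $B$.
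\end{lemma}

\begin{proof}
Let $L=\lceil\sqrt d\rceil$ and $p=\exp(-1/2-2d^{-0.1})$. Set $\theta(k)=\Pr[\mathrm{Bin}(L,e^{-k/d})\ge pL]$. For large $d$, the number $e^{-k/d}$ is at least $p+d^{-0.1}/3$ in the first range of $k$, and at most $p-d^{-0.1}/3$ in the second. By Hoeffding's inequality the error in both ranges is at most $\exp(-2d^{0.3}/9)\le\delta$.

The operator equals $\sum_{j\ge pL}\binom LjT^j(\mathrm{Id}-T)^{L-j}$, where $T$ is the noise operator with correlation $e^{-1/d}$. Since $T$ is a contraction on $L^\infty$, the norm is at most $\sum_j\binom Lj2^{L-j}=3^L$.
\end{proof}

Call $P\ge11$ \emph{admissible for $d$} if \eqref{eq:adm} holds for this $d$ and all $n$ and $f$. Increasing $P$ preserves admissibility.

\begin{lemma}\label{lem:step}
There are absolute constants $d_0,C_0$ such that, if $d\ge d_0$ and $P$ is admissible for $d'$, then $P'=(1+C_0d^{-0.1})P$ is admissible for $d$.
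\end{lemma}

\begin{proof}
Let $f$ be a bounded random function on $\zo^n$. Put $K=\E I(f)$ and $W=33d^2$. Lemma~\ref{lem:junta}(b) handles the terms of \eqref{eq:adm} with $a\ge W$, so we construct codes for $a<W$.

\medskip\noindent\textbf{Step 1: reduce the number of variables.} Take $J=J(f)$ from Lemma~\ref{lem:junta}(a) with $\ell=3d$. Then
\[ |J|\le m:=2^{10d},\qquad \E\|f-f_J\|_{\le d}^2\le(3/8)^dK. \]
Rename the variables of $J$ as $1,\dots,|J|$, in order. This turns $f_J$ into a bounded random function $g$ on $\zo^m$ with $\E I(g)\le K$.

\medskip\noindent\textbf{Step 2: split the variables.} Given a partition $[m]=A_1\sqcup A_2$, call a set $S$ with $|S|\le d$ \emph{unbalanced} if one of the parts contains more than $d/2+d^{0.9}$ of its elements. Under a uniformly random partition, this has probability at most $2\exp(-2d^{0.8})$ for each $S$. So we can fix a partition into nonempty parts with
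\begin{equation}\label{eq:unbal}
\sum_{S\text{ unbalanced}}\E\,\widehat g(S)^2\le\delta .
\end{equation}
View $g$ as a function on $X\times Y$, where $X=\zo^{A_1}$ and $Y=\zo^{A_2}$. Let $\Theta_X$ and $\Theta_Y$ be the operators from Lemma~\ref{lem:filter}.

\medskip\noindent\textbf{Step 3: encode the rows and columns.} For uniform $x\in X$, the row $g(x,\cdot)$ is a bounded random function. Its expected influence is $K_2=\E\sum_{i\in A_2}\|\partial_ig\|_1$. Define $K_1$ in the same way for columns, so that $K_1+K_2\le K$.

Put $Q=11d\,2^{Pd'}\ge2^{Pd'}\log2m$. Take an optimal $2^aQ$-bit code for the random row at degree $d'$. Let $R_a$ be obtained from $g$ by replacing each row with the conditional expectation that corresponds to its codeword. Since $0\le\theta\le1$, and $\theta\le\delta$ above $d'$,
\[ \|g-R_a\|_\Theta^2\le\E\,\|g(x,\cdot)-R_a(x,\cdot)\|_{\le d'}^2+4\delta .\]
As $P$ is admissible for $d'$, this gives $\sum_{a<W}\|g-R_a\|_\Theta^2\le P(K_2+d')+4W\delta$. Define $C_b$ in the same way from the columns. Lemma~\ref{lem:sub} gives codes $M_a$ for $g$ with
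\[ \sum_{a<W}\big\|g-\E[g\mid M_a]\big\|_\Theta^2\le P(K+2d')+8W\delta+1 .\]
The seminorm $\|\cdot\|_\Theta$ gives weight at least $(1-\delta)^2$ to each set of size at most $d$ that is not unbalanced. With \eqref{eq:unbal}, this yields
\[ \E\big\|g-\E[g\mid M_a]\big\|_{\le d}^2\le(1-\delta)^{-2}\big\|g-\E[g\mid M_a]\big\|_\Theta^2+\delta .\]

\medskip\noindent\textbf{Step 4: add up.} Encode $f$ by the pair $(J,M_a)$. To decode, keep the Fourier coefficients of $\E[g\mid M_a]$ on subsets of $[|J|]$ and restore the names of the variables. Since $2Pd'\ge11d$, the number of bits is at most
\[ 2^{10d}\log2n+2^a\cdot300W^5B^4Q^2\le2^{a+2Pd'+O(\sqrt d)}\log2n\le2^{P'd+a}\log2n .\]
Here we used $2d'\le(1+7d^{-0.1})d$, and took $C_0$ to be a large constant. Including the terms with $a\ge W$, the sum of the errors is at most
\[ (1-\delta)^{-2}\big(P(K+2d')+8W\delta+1\big)+W\delta+W(3/8)^dK+22d(3/8)^d(K+1). \]
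For large $d$ this is at most $(1+4\delta)P(K+2d')+2\le P'(K+d)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Enlarge $d_0$ so that $d'\le2d/3$ for $d\ge d_0$. By Lemma~\ref{lem:junta}(b), the number $33d_0$ is admissible for every $d<d_0$. For larger $d$, iterate $d\mapsto d'$ until the value falls below $d_0$. The values decrease at least geometrically, so the product of the factors $1+C_0d^{-0.1}$ from Lemma~\ref{lem:step} is bounded by an absolute constant.
\end{proof}

\subsection{From Codes to Covers}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
We first amplify the distance by taking products. Let $k$ be the least odd integer with $k\ge1/\eps$. For $f\in\mathcal F$, let $f^{\otimes k}$ be the product of $k$ copies of $f$ on disjoint variables. Its total influence is at most $K'=kK\le3K/\eps$. Since $k$ is odd, distinct $f,g\in\mathcal F$ satisfy
\[ \langle f^{\otimes k},g^{\otimes k}\rangle=(1-2\,\dist_\cU(f,g))^k\le e^{-2}, \]
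and hence $\|f^{\otimes k}-g^{\otimes k}\|_2^2>1$.

Let $F=f^{\otimes k}$ for a uniformly random $f\in\mathcal F$, and let $d=\lceil20K'\rceil$. The Fourier weight of $F$ above degree $d$ is at most $1/20$. The terms of \eqref{eq:adm} are nonincreasing, so the term with $a=\lceil20P(K'+d)\rceil$ is also at most $1/20$. Thus there is a code $M$ with $q=2^{O(K')}\log(2nk)$ bits such that
\[ \E\,\|F-\E[F\mid M]\|_2^2\le1/10 .\]
At least half of the outcomes of $F$ have squared error at most $1/5$. No two of them share a codeword, since their squared distance would then be at most $4/5$. Hence $|\mathcal F|\le2^{q+1}$, and $q\le2^{O(K/\eps)}\log2n$.
\end{proof}

\section{Application: Monotone Functions}

We use the following reduction. A \emph{proper learner} always outputs a monotone function. When $f$ is monotone and $\cD\in\bbD$, its error is below $\eps$ with probability at least $7/8$.

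\begin{lemma}[{\cite[Lemmas 2.2 and 3.3, and Section 3.2]{CFHS26}}]\label{lem:reduction}
Let $\bbD$ be $\{\cU\}$ or $\Dprod$. If monotone functions have a proper learner under $\bbD$ that uses $s(\eps)$ samples and no queries, then they have a non-adaptive $\bbD$-robust tester of cost $O(n(s(\eps/8)+1/\eps))$.
\end{lemma}

Briefly, one learns a hypothesis and compares it with $f$ on fresh samples. This is repeated under $\cD$, and under $\cU$ or the product of the marginals of $\cD$. The tester abstains if the two acceptance rates differ noticeably.

We also use the standard consequence of the Chernoff bound for a finite class $\cH$. If some member of $\cH$ is within $\eps$ of $f$, then with probability at least $0.99$ the member with the fewest mistakes on $O(\log(2|\cH|)/\eps)$ samples is within $4\eps$ of $f$. So for Theorem~\ref{thm:upper} it suffices to find a class $\cH$ of monotone functions, with $\log|\cH|\le2^{O(\sqrt n/\eps)}$, that contains a function within $O(\eps)$ of the target.

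\subsection{The Uniform Distribution}

\begin{proof}[Proof of Theorem~\ref{thm:upper} for $\{\cU\}$]
Let $\cH$ be a maximal family of monotone functions with pairwise distances greater than $\eps$. By maximality, every monotone function is within $\eps$ of $\cH$. Monotone functions have total influence at most $\sqrt n$, so Theorem~\ref{thm:entropy} gives $\log|\cH|\le2^{O(\sqrt n/\eps)}$.
\end{proof}

\subsection{Product Distributions}

Following \cite{HY22,Bla24}, we pass to a grid and write each coordinate in binary. The obvious influence bound for the resulting function loses a logarithm, so we need a slightly better one.

\begin{lemma}\label{lem:bits}
Let $f\colon\{0,\dots,2^\ell-1\}^n\to\{\pm1\}$ be monotone. As a function of the $n\ell$ binary digits of its input, $f$ has total influence at most $5\sqrt n$.
\end{lemma}

\begin{proof}
Let $g_i(u)=\E[f(x)\mid x_i=u]-\E f$. These functions are nondecreasing, and $\sum_i\|g_i\|_2^2\le1$. Let $a_1\le\dots\le a_{2^j}$ be the averages of $g_i$ over the $2^j$ dyadic blocks of equal length. Each has absolute value at most $2^{j/2}\|g_i\|_2$.

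The function $f$ is monotone in every digit. So the influence of the $j$th most significant digit of $x_i$ is its degree-one Fourier coefficient, which is
\[ 2^{-j}\sum_s(a_{2s}-a_{2s-1})\le2^{-j}(a_{2^j}-a_1)\le2\cdot2^{-j/2}\|g_i\|_2 .\]
Summing over $j\ge1$ and over $i$ gives at most $5\sum_i\|g_i\|_2\le5\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper} for $\Dprod$]
Let $f$ be monotone and let $\cD\in\Dprod$. Draw $N=\Theta((n/\eps)^2\log2n)$ samples. By the Dvoretzky--Kiefer--Wolfowitz inequality, with probability at least $0.99$ the following holds in every coordinate: each interval containing no sampled value has mass at most $\eps/n$. Assume this.

Let $\rk(x)_i$ be the number of samples whose $i$th coordinate is at most $x_i$. This is a monotone map to $G=\{0,\dots,N\}^n$, and $\rk(\cD)$ is a product distribution. Round each $x_i$ down to the nearest sampled value, or to $-\infty$ if there is none. Extend $f$ by $0$ to points with a coordinate $-\infty$. The value of $f$ at the rounded point is $\tilde f(\rk(x))$ for a monotone function $\tilde f$ on $G$.

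Round one coordinate at a time. With the others fixed, $f$ is the indicator of an upper half-line, so its value changes only when $x_i$ lies in one particular interval containing no sampled value. Hence $\dist_\cD(f,\tilde f\circ\rk)\le\eps$.

Put $\ell=\lceil\log(n(N+1)/\eps)\rceil$. Call a product distribution on $G$ \emph{dyadic} if its marginal probabilities are multiples of $2^{-\ell}$. Every product distribution on $G$ is within total variation distance $\eps$ of a dyadic one, and there are $2^{\mathrm{poly}(n/\eps)}$ dyadic distributions.

A dyadic $\mu$ is the image of the uniform distribution on $\{0,\dots,2^\ell-1\}^n$ under a map that is nondecreasing in each coordinate. By Lemma~\ref{lem:bits} and Theorem~\ref{thm:entropy}, a maximal family $\cH_\mu$ of monotone functions on $G$ with pairwise $\mu$-distances greater than $\eps$ satisfies $\log|\cH_\mu|\le2^{O(\sqrt n/\eps)}\log(2n\ell)$.

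Let $\cH$ consist of the functions $h\circ\rk$, where $h\in\cH_\mu$ for some dyadic $\mu$. These functions are monotone, one of them is within $3\eps$ of $f$, and $\log|\cH|\le2^{O(\sqrt n/\eps)}$. Fresh samples now select a hypothesis from $\cH$.
\end{proof}

\section{Algorithmic Technique II: Local Search}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $m=\lceil3/\eps\rceil$ and $w=\lceil\sqrt{2n\ln(10(m+1))}\rceil$, so that $\tau\le w=O(\tau)$. The tester does the following.
\begin{enumerate}
\item Draw $x_0,\dots,x_m$ from $\cD$. Let $V$ be the set of points whose weight is within $w$ of $|x_0|$. Abstain if some sample lies outside $V$.
\item Query every point of $V$ that is comparable with one of $x_1,\dots,x_m$. Reject if this reveals a violation of monotonicity, and accept otherwise.
\end{enumerate}
There are at most $m\sum_{j\le2w}\binom nj\le m(2n/\tau)^{2w}$ queries, and $m\le2^{O(\tau)}$ because $\log(1/\eps)\le n$.

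\textbf{Completeness.} A monotone function is never rejected.

\textbf{Soundness.} Let $f$ be $\eps$-far under $\cD$, and fix $x_0$. Let $V'$ be the set of points of $V$ that form no violation with any point of $V$. The restriction of $f$ to $V'$ is monotone, so it extends to a monotone function on the cube. Thus $\cD(V')<1-\eps$. Acceptance requires $x_1,\dots,x_m\in V'$, which has probability at most $e^{-3}<1/20$.

\textbf{Assertiveness.} Under a product distribution, the weight of a sample differs from its mean by more than $w/2$ with probability at most $2e^{-w^2/(2n)}$. So the tester abstains with probability at most $1/5$.
\end{proof}

\section{Lower Bound for Testing Monotonicity}

\subsection{Notation and Parameters}

Fix integers $t\le r\le n/100$. The hidden pairs will be at distance $t$, and the DNF terms will have length $r$. Define
\[ b_j=2^{-n}\binom nj,\qquad \phi_j=1-2^{-(2j/n)^r},\qquad \nu_j=\min\{b_j\phi_j,\ b_{j+t}(1-\phi_{j+t})\}, \]
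with $\nu_j=0$ unless $0\le j\le n-t$. Put $\eta=\sum_j\nu_j$. We prove the following form of the lower bound.

\begin{theorem}\label{thm:tech}
There is a constant $t_0$ with the following property. If $t_0\le t\le r\le n/100$ and $0<\eps\le\eta-e^{-r/1000}$, then no $\{\cU\}$-picky monotonicity tester uses at most $e^{r/1000}$ samples and at most $e^{t/1000}$ adaptive queries.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
A function $f$ on the cube extends to $\R^n$ by $v\mapsto f(\mathbf 1[v_1\ge1],\dots,\mathbf 1[v_n\ge1])$. This preserves monotonicity and being $\eps$-far under $\cD$, and $\cU$ is a product distribution. So it suffices to treat $\{\cU\}$. Note also that a lower bound at one value of $\eps$ applies at all smaller values.

\textbf{Large $\eps$.} Take $t=r=\lfloor\alpha\sqrt n\rfloor$ for a constant $\alpha>0$. Let $\varphi$ be the standard normal density. Writing $j=n/2+u\sqrt n/2$, the local central limit theorem and Fatou's lemma give
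\[ \liminf_{n\to\infty}\eta\ge\int_\R\min\Big\{\varphi(u)\big(1-2^{-e^{\alpha u}}\big),\ \varphi(u+2\alpha)\,2^{-e^{\alpha(u+2\alpha)}}\Big\}\,du .\]
The integral tends to $1/2$ as $\alpha\to0$. For small enough $\alpha=\alpha(\gamma)$, Theorem~\ref{thm:tech} therefore gives cost $2^{\Omega(\sqrt n)}$ at $\eps=1/2-\gamma$. This covers all $\eps\ge e^{-400}$.

\textbf{Small $\eps$.} There are at least $t$ integers $j\in[n/2-2t,n/2-t]$. For each of them we have $b_{j+t}\ge b_j$ and $1-\phi_{j+t}\ge1/2$. We also have
\[ \phi_j\ge\tfrac12(1-4t/n)^r\ge\tfrac12e^{-5rt/n},\qquad b_j\ge(1-8t/n)^{2t}\,b_{\lfloor n/2\rfloor}\ge\frac{e^{-18t^2/n}}{2\sqrt n}. \]
Since $t\le r$, it follows that
\begin{equation}\label{eq:eta}
\eta\ge\frac t{4\sqrt n}\,e^{-23rt/n}.
\end{equation}
Let $k=\ln(1/\eps)$, and suppose $400\le k\le n/10^9$. Take $t=r=\lfloor\sqrt{nk}/10\rfloor$. Then $t\ge\sqrt n$, so $\eta\ge e^{-0.23k}/4\ge2\eps$. Also $r\ge1000k$, so $e^{-r/1000}\le\eps$. Theorem~\ref{thm:tech} gives cost $2^{\Omega(\tau)}$. At $k=n/10^9$ this is $2^{\Omega(n)}$, which covers all smaller $\eps$.
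\end{proof}

\begin{remark}
Theorem~\ref{thm:tech} also contains the trade-off of \cite[Theorem 7.1]{CFHS26}, now for adaptive testers. For $n^{-1/6}\le\eps\le1/200$ and large $n$, take $t=\lceil22\eps\sqrt n\rceil$ and $r=\lfloor n/(23t)\rfloor$. Then \eqref{eq:eta} gives $\eta\ge2\eps$. So a tester needs $2^{\Omega(\sqrt n/\eps)}$ samples or $2^{\Omega(\eps\sqrt n)}$ queries, and $\eps\sqrt n\ge n^{1/4}/\sqrt\eps$ in this range.
\end{remark}

\subsection{Overview of the Proof of Theorem~\ref{thm:tech}}

We construct a random monotone function $f$ and a random pair $(g,\cD)$. Below, $o(1)$ tends to $0$ as $t\to\infty$, uniformly in $r$ and $n$.

\begin{lemma}\label{lem:far}
If $\eps\le\eta-e^{-r/1000}$, then $g$ is $\eps$-far under $\cD$ with probability $1-o(1)$.
\end{lemma}

\begin{lemma}\label{lem:indist}
For every algorithm with $s\le e^{r/1000}$ samples and $q\le e^{t/1000}$ adaptive queries, the acceptance probabilities on $(f,\cU)$ and $(g,\cD)$ differ by $o(1)$.
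\end{lemma}

A picky tester accepts $(f,\cU)$ with probability at least $3/4$. By Lemma~\ref{lem:far} it accepts $(g,\cD)$ with probability at most $1/4+o(1)$. So the two lemmas prove Theorem~\ref{thm:tech}.

\subsection{The Construction}

\paragraph{Terms and the YES function.}
A \emph{term} is a tuple $T\in[n]^r$. A point $z$ \emph{satisfies} $T$ if $z_i=1$ for every entry $i$ of $T$. A \emph{standard family} contains each term an independent Poisson number of times, with mean $(2/n)^r\ln2$. The number of its members satisfied by $z$ is Poisson with mean $\lambda(z)=(2|z|/n)^r\ln2$, so it is nonzero with probability $\phi_{|z|}$.

For a family $\cT$, let $f_\cT(z)=1$ if $|z|>0.51n$ or $z$ satisfies a member of $\cT$, and let $f_\cT(z)=0$ otherwise. This function is monotone. The YES function is $f=f_\cT$ for a standard family $\cT$.

\paragraph{Gadgets.}
A \emph{gadget} consists of one or two labeled points. For each $j$, exactly one of the following outcomes has the stated probability.
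\begin{itemize}
\item With probability $2\nu_j$, it is a \emph{pair} $x\prec y$, with $x$ labeled $1$ and $y$ labeled $0$. Here $x$ is uniform of weight $j$, and $y$ is obtained by flipping a uniform set of $t$ zeros of $x$.
\item With probability $b_j\phi_j-\nu_j$, it is a single uniform point of weight $j$, labeled $1$.
\item With probability $b_j(1-\phi_j)-\nu_{j-t}$, it is a single uniform point of weight $j$, labeled $0$.
\end{itemize}
These probabilities are nonnegative, and summed over $j$ they give $1$.

Each point $v$ of the gadget independently receives a \emph{planted} family $\cP_v$. It is a standard family restricted to the terms satisfied by $v$, conditioned to be nonempty if $v$ is labeled $1$ and empty if $v$ is labeled $0$.

A \emph{representative} of the gadget is a uniformly random one of its points. By the choice of probabilities, a representative $v$ is uniform on $\zo^n$ and is labeled $1$ with conditional probability $\phi_{|v|}$. Consequently,
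\begin{equation}\label{eq:rep}
\text{given $v$, the family $\cP_v$ is a standard family on the terms satisfied by $v$.}
\end{equation}

\paragraph{The NO instance.}
Draw $L=\lceil e^{r/250}\rceil$ independent gadgets, and an independent standard family of \emph{base} terms. The distribution $\cD$ picks a uniform gadget and then a representative of it.

If some gadget point is within distance $n/10$ of $z$, the nearest one \emph{owns} $z$, with ties broken by a fixed rule. We declare that
\begin{itemize}
\item a base term is \emph{live} at $z$ unless $z$ has an owner that satisfies it;
\item a term of $\cP_w$ is \emph{live} at $z$ if $w$ owns $z$ or $d(z,w)>n/10$.
\end{itemize}
Set $g(z)=1$ if $|z|>0.51n$ or $z$ satisfies a term that is live at $z$. Otherwise set $g(z)=0$.

\paragraph{Two estimates.}
Call a point \emph{central} if its weight lies in $[0.49n,0.51n]$. Call the gadgets \emph{regular} if all their points are central and points of different gadgets are at distance greater than $n/4$. A gadget meets a fixed set with probability at most twice the uniform measure of that set. So by Hoeffding's inequality, regularity fails with probability at most $4Le^{-n/5000}+2L^2e^{-n/8}=o(1)$.

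\begin{claim}\label{cl:distant}
Let $w$ be central, $|z|\le0.51n$, and $d(z,w)>n/10$. The expected number of terms of a standard family satisfied by both $z$ and $w$ is at most $0.92^r$. If $w$ is a gadget point, then given its position and label, $z$ satisfies a term of $\cP_w$ with probability at most $2\cdot0.94^r$.
\end{claim}

\begin{proof}
We have $|z\wedge w|=(|z|+|w|-d(z,w))/2<0.46n$, so $\lambda(z\wedge w)\le0.92^r$. For label $0$ the planted family is empty. For label $1$ the probability is at most
\[ \frac{\lambda(z\wedge w)}{1-e^{-\lambda(w)}}\le\lambda(z\wedge w)\Big(1+\frac1{\lambda(w)}\Big)\le0.92^r+(46/49)^r .\qedhere\]
\end{proof}

\subsection{The NO Functions are Far from Monotone}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Condition on regular positions and on the labels. Every gadget point owns itself. By Claim~\ref{cl:distant}, except with probability $O(L^2\,0.94^r)=o(1)$, no gadget point satisfies a term planted in another gadget. Assume this, and consider a pair $x\prec y$.

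The family $\cP_x$ is nonempty and live at $x$, so $g(x)=1$. At $y$, the base terms that $y$ satisfies are not live, and $\cP_y$ is empty. The terms of $\cP_x$ are not live at $y$ either, because $d(x,y)=t\le n/10$ and $x$ does not own $y$. So $g(y)=0$.

Any monotone function therefore disagrees with $g$ on a point of every pair, and that point has mass $1/(2L)$. The number of pairs has distribution $\mathrm{Bin}(L,2\eta)$. By Chebyshev's inequality it exceeds $2L(\eta-L^{-1/4})$ with probability $1-o(1)$. Finally, $L^{-1/4}\le e^{-r/1000}$.
\end{proof}

\subsection{Indistinguishability}

\begin{proof}[Proof of Lemma~\ref{lem:indist}]
Fix the algorithm's coins. We may assume it draws all its samples first. Except with probability $s^2/L=o(1)$, its samples from $\cD$ come from distinct gadgets. Fix their distinct indices. The samples $v_1,\dots,v_s$ are now independent representatives. Call all other gadget points \emph{unsampled}.

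Let $\cT^*$ consist of $\cP_{v_1},\dots,\cP_{v_s}$ together with the base terms satisfied by no sample, and let $f^*=f_{\cT^*}$. Write $\mathcal V$ for the data consisting of the samples, their planted families, and those base terms.

\medskip\noindent\textbf{Step 1: $f^*$ looks like a YES function.} The samples are independent and uniform. With probability $1-o(1)$ they are central and at pairwise distances greater than $n/4$; assume this from now on. Given the samples, \eqref{eq:rep} shows that $\cT^*$ is a standard family, except that a term satisfied by $k\ge2$ samples has $k$ times the standard mean. So $\cT^*$ can be generated as a standard family plus extra terms. By Claim~\ref{cl:distant}, the expected number of extra terms is at most $s^2\,0.92^r=o(1)$. Thus $(v_1,\dots,v_s,f^*)$ is within total variation distance $o(1)$ of $s$ uniform samples and an independent copy of $f$.

\medskip\noindent\textbf{Step 2: when $g$ and $f^*$ agree.} Both functions equal $1$ above weight $0.51n$. For $|z|\le0.51n$, consider these events.
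\begin{enumerate}
\item[(B1)] An unsampled point owns $z$.
\item[(B2)] $z$ satisfies a term of $\cP_w$, for some central unsampled $w$ with $d(z,w)>n/10$.
\item[(B3)] $z$ satisfies a base term that is also satisfied by a sample $v$ with $d(z,v)>n/10$.
\end{enumerate}
Suppose the gadgets are regular and none of these occurs. A sample within distance $n/10$ of $z$ must own $z$, because the owner is not unsampled and the other samples are too far away. We now check each kind of term satisfied by $z$.
\begin{itemize}
\item A term planted at a sample is live at $z$, since that sample owns $z$ or is at distance greater than $n/10$.
\item A term planted at an unsampled point is not live, since (B1) and (B2) fail.
\item A base term satisfied by no sample is live, since (B1) fails.
\item A base term satisfied by a sample $v$ is not live. Indeed (B3) fails, so $d(z,v)\le n/10$ and $v$ owns $z$.
\end{itemize}
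So the live terms satisfied by $z$ are exactly the terms of $\cT^*$ satisfied by $z$, and $g(z)=f^*(z)$.

\medskip\noindent\textbf{Step 3: the bad events are unlikely.} Run the algorithm with samples $v_1,\dots,v_s$ on the function $f^*$. All its queries are determined by $\mathcal V$. Condition on $\mathcal V$, and let $z$ be one of these queries or one of the samples, with $|z|\le0.51n$.

The base terms satisfied by some sample are independent of $\mathcal V$, given the samples. So are the planted families of unsampled points, given their positions and labels. By Claim~\ref{cl:distant}, (B2) has probability at most $4L\,0.94^r$ and (B3) has probability at most $s\,0.92^r$.

For (B1), the gadgets containing no sample are independent of $\mathcal V$. One of them has a point within distance $n/10$ of $z$ with probability at most $2Le^{-n/8}$.

It remains to consider an owner $w$ that forms a pair with a sample $v$. This requires $d(z,v)\le n/10+t\le0.11n$, which holds for at most one sample. It also requires $d(z,w)\le d(z,v)$, which is impossible when $z=v$. Given $\mathcal V$ and given that $w$ exists, $w$ is obtained from $v$ by flipping a uniform $t$-subset of its zeros (label $1$) or of its ones (label $0$). In either case there are at least $0.49n$ coordinates to choose from. For $d(z,w)\le d(z,v)$ to hold, at least half of the chosen coordinates must be among the at most $0.11n$ where $z$ and $v$ differ. This has probability at most
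\[ 2^t(11/49)^{t/2}\le0.95^t .\]

A union bound over the queries and samples shows that a bad event occurs with probability at most
\[ q\,0.95^t+(q+s)\big(4L\,0.94^r+s\,0.92^r+2Le^{-n/8}\big)=o(1). \]
If none occurs and the gadgets are regular, then $g$ and $f^*$ agree at every sample and at every query of the run on $f^*$. The run on $g$ is then identical. Together with Step 1, this proves the lemma.
\end{proof}

\end{document}
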